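\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{claim}[prop]{Claim}
\newtheorem{cor}[prop]{Corollary}

\newcommand{\oo}{\omega}
\newcommand{\ee}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\Na}{\nabla}
\newcommand{\pbp}{\sqrt{-1}\partial\bar\partial}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cB}{\mathcal B}
\newcommand{\tS}{\tilde S}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ca}{Ca}

\title{The Calabi flow and its singular times on K\"ahler surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

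\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

E. Calabi \cite{Ca} proposed to find a canonical metric in a K\"ahler class by minimizing the $L^2$ norm of the scalar curvature. For this purpose he introduced the flow
\begin{equation}\label{flow}
\frac{\partial\varphi}{\partial t}=S(\oo_\varphi)-\bar S,\qquad \oo_\varphi=\oo+\pbp\varphi,
\end{equation}
which decreases both the Calabi energy and Mabuchi's $K$-energy. When the class contains no extremal metric, the flow is expected to lead to extremal metrics with singularities. This picture has been tested on projective bundles, where the construction of \cite{ACGF} reduces the problem to one variable. There H. Li \cite{Li} read off the behavior of the two energies from the sign of the extremal polynomial, and showed that in the borderline case the manifold splits into pieces with cusp-like extremal metrics. On a ruled surface, Sz\'ekelyhidi \cite{Sz} obtained such splittings from the flow of a symmetric metric. Without symmetry, the first difficulty is that the flow is not known to exist for all time. In this paper we show that on every compact K\"ahler surface it does, apart from a set of times of Hausdorff dimension zero.

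X. X. Chen conjectured that \eqref{flow} never becomes singular. This is true on Riemann surfaces \cite{Chr,Ch3}, but the recent preprint \cite{OA} constructs a finite time singularity on $\mathbb{CP}^{10}$. Complex dimension two is the critical case, in which the Calabi energy is scale invariant. The known results there need additional hypotheses. The flow can be extended as long as one has a bound on the Ricci curvature \cite{CH1}, on the scalar curvature \cite{CC1}, on its $L^p$ norm for some $p>2$ \cite{LZZ}, or on the Sobolev constant \cite{LWZ1}. Other results restrict the K\"ahler class and the initial energy \cite{CH2,LWZ2}.

In another direction, Streets \cite{St1,St2} constructed a global weak solution as the gradient flow of the $K$-energy in a metric completion of the space of potentials. Berman--Darvas--Lu \cite{BDL} realized it in the finite energy class $\cE^2$. This {\it weak Calabi flow} is unique, and it agrees with the smooth flow as long as the latter exists. A priori, its values after a singular time are only plurisubharmonic functions of finite energy. Our main result is:

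\begin{theo}\label{theo1}
Let $(X,\oo)$ be a compact K\"ahler surface, and let $\varphi_t$ be the weak Calabi flow starting at any $\varphi_0\in\cE^2$. There is a closed subset $\Sigma\subset(0,\infty)$ of Hausdorff dimension zero such that, on $X\times((0,\infty)\setminus\Sigma)$, the function $\varphi$ is smooth, $\oo_{\varphi_t}>0$, and \eqref{flow} holds classically.
\end{theo}

There is no assumption on the surface, the class, the size of the energy, or the symmetry of $\varphi_0$. In particular, the Calabi flow of any smooth metric has a canonical continuation for all time which is a smooth K\"ahler metric on an open set of times of full measure. The statement is analogous to the structure theorem of Leray \cite{Le} and Scheffer \cite{Sc} for the Navier--Stokes equations. We do not prove that $\Sigma$ is empty, so Chen's conjecture remains open on surfaces. However, we can control the potential at the exceptional times as well:

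\begin{theo}\label{theo2}
In the situation of Theorem \ref{theo1}, for every $t>0$ and every $q<\infty$ we have
$$\varphi_t\in W^{2,q}(X),\qquad \oo_{\varphi_t}^2=e^{F_t}\oo^2\quad\hbox{with}\quad e^{|F_t|}\in L^q(X).$$
In particular, $\varphi_t\in C^{1,\gamma}(X)$ for all $\gamma<1$.
\end{theo}

Next we return to the energy functionals. On the bundles studied in \cite{Li}, the modified $K$-energy is bounded from below exactly when the infimum of the modified Calabi energy is zero. This equivalence fails on general surfaces, by the example of Tian--Zhang \cite{TZ} combined with Li--Wang \cite{LW}. What remains true is that a single flow line of smooth metrics minimizes both energies:

\begin{cor}\label{cor}
In the situation of Theorem \ref{theo1}, as $t\to\infty$ outside $\Sigma$, the Calabi energy and the $K$-energy of the smooth metrics $\oo_{\varphi_t}$ converge to their respective infima over all K\"ahler metrics in $[\oo]$.
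\end{cor}

For the weak flow, with the Calabi energy replaced by a metric slope, statements of this kind are known (cf. \cite{St2,Xia,LW}). The new point is that they are realized by smooth metrics on the flow itself. Finally, we show that dimension two is sharp for arbitrary initial data:

\begin{theo}\label{theo3}
On $\mathbb{CP}^n$ with $n\geq3$, there is $\varphi_0\in\cE^2$ whose weak Calabi flow $\varphi_t$ is unbounded for every $t\geq0$.
\end{theo}

The proof of Theorem \ref{theo1} has three steps. We first show by a degree argument that one implicit time step, taken from a bounded potential, produces a $W^{4,q}$ potential whose scalar curvature is the velocity of a geodesic. We then show that the squares of these scalar curvatures are uniformly integrable near any fixed positive time. This is enough for a critical version of the Chen--Cheng estimates, and it gives Theorem \ref{theo2}. Lastly, we compare the time steps $h$ and $h/2$. If the Calabi energy drops by $O(h^\beta)$ on $[t,t+h]$, the comparison bounds the scalar curvature in $L^p$ for $p<2+\beta$, which is subcritical. Since the Calabi energy is monotone, such a $\beta>0$ exists outside a set of dimension zero.

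The estimates in Section 3 follow the method of Chen--Cheng \cite{CC1,CC2}, with auxiliary Monge--Amp\`ere equations used in the manner of Guo--Phong \cite{GP}. Subcritical estimates like Proposition \ref{sub} appear in \cite{LS,LZZ}. We include a proof because we need a twisted version.

\section{The weak Calabi flow}

Let $(X,\oo)$ be a compact K\"ahler manifold of dimension $n$, scaled so that $\int_X\oo^n=1$, and let $\cH$ be the space of smooth K\"ahler potentials. We denote by $\cW$ the larger space of $\psi\in\bigcap_{q<\infty}W^{4,q}(X)$ with $\oo_\psi>0$. For $\psi\in\cW$ we write
$$F=\log\frac{\oo_\psi^n}{\oo^n},\quad \Delta_\psi=\tr_\psi\pbp,\quad S_\psi=\tr_\psi\Ric(\oo_\psi),\quad \tS_\psi=S_\psi-\bar S,$$
where $\bar S$ is the average scalar curvature. With $\rho=\Ric(\oo)$ we have
\begin{equation}\label{DF}
\Delta_\psi F=\tr_\psi\rho-S_\psi .
\end{equation}
The norm of $L^p(\oo_\psi^n)$ is written $\|\cdot\|_{p,\psi}$, and $(\cdot,\cdot)_\psi$ is the $L^2(\oo_\psi^n)$ product. Norms without the index $\psi$ refer to $\oo$. The Calabi energy is $\Ca(\psi)=\|\tS_\psi\|_{2,\psi}^2$, and the entropy is $\Ent(\psi)=\int_XF\oo_\psi^n\geq0$.

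\subsection{The space of potentials}

We use the following results of Chen \cite{Ch1} and Darvas \cite{Da1,Da2}. The norms $\|\cdot\|_{p,\psi}$ define a length metric $d_p$ on $\cH$, whose completion is the finite energy class $\cE^p$. Convergence in $d_p$ implies convergence in $L^1$. Every bounded $\oo$-psh function is the $d_p$-limit of a decreasing sequence in $\cH$. We write $d=d_2$. Then $d_1\leq d$, the space $(\cE^2,d)$ is CAT(0), and
\begin{equation}\label{basic}
|\sup_X u|\leq C(1+d_1(0,u)),\qquad \|u-w\|_{2,u}\leq C_0\,d(u,w).
\end{equation}

Two bounded $\oo$-psh functions $u,w$ are joined by a weak geodesic $u_t$, which has constant speed for every $d_p$. It is convex in $t$, it depends continuously on $u,w$ in the sup norm, and $|u_t|\leq B$ if $|u|,|w|\leq B$. Its initial velocity
$$v(u,w)=\lim_{t\downarrow0}\frac{u_t-u}{t}=\inf_{t>0}\frac{u_t-u}{t}$$
satisfies
\begin{equation}\label{vbound}
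\inf_X(w-u)\leq v(u,w)\leq w-u.
\end{equation}
If $u,w$ are K\"ahler potentials of class $C^2$, then
\begin{equation}\label{dp}
d_p(u,w)=\|v(u,w)\|_{p,u},\qquad \int_Xv(u,w)\,\oo_u^n=E(w)-E(u),
\end{equation}
where $E$ is the Aubin--Mabuchi energy. By \eqref{vbound}, \eqref{dp} and approximation, $\oo$-psh functions with $|u|,|w|\leq B$ satisfy
\begin{equation}\label{interp}
d_p(u,w)^p\leq(2B)^{p-2}d(u,w)^2,\qquad p\geq2.
\end{equation}

\subsection{The $K$-energy}

The $K$-energy $\cM$ has first variation $-\tS_\psi\,\oo_\psi^n$. For a K\"ahler form $\chi\in[\oo]$, let $\cJ_\chi$ be the functional with first variation $(\tr_\psi\chi-n)\oo_\psi^n$. Both are normalized to vanish at $0$. The Chen--Tian formula gives (cf. \cite{CC2})
\begin{equation}\label{CT}
\cM(\psi)\geq\Ent(\psi)-C_1d_1(0,\psi)-C.
\end{equation}
By \cite{BB,BDL}, the same formula extends $\cM$ to a lower semicontinuous, geodesically convex function $\cE^2\to(-\infty,\infty]$. Moreover $\cH$ is {\it dense in energy}: every $u\in\cE^2$ is the $d$-limit of a sequence $u_j\in\cH$ with $\cM(u_j)\to\cM(u)$.

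\begin{lem}\label{lemv}
Let $a,b\in\cH$.
\begin{enumerate}
\item[(1)] If $\psi_j\to\psi$ in $C^2$ and $\oo_\psi>0$, then $v(\psi_j,a)\to v(\psi,a)$ in $L^q$ for all $q<\infty$.
\item[(2)] For $\psi\in\cW$ we have $\|v(\psi,a)-v(\psi,b)\|_{2,\psi}\leq d(a,b)$.
\item[(3)] For $\psi\in\cW$ and $v=v(\psi,a)$ we have
$$\cM(a)\geq\cM(\psi)-(\tS_\psi,v)_\psi,\qquad \cJ_\chi(a)\geq\cJ_\chi(\psi)+(\tr_\psi\chi-n,v)_\psi.$$
\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $v_j=v(\psi_j,a)$ and $v=v(\psi,a)$. These functions are uniformly bounded, and after adding a constant to $a$ they are nonnegative. The velocity is an infimum of quotients which depend continuously on $\psi$, so $\limsup v_j\leq v$ pointwise. Hence $(v_j^2-v^2)_+\to0$ in $L^1$. By \eqref{dp} we also have $\int_X(v_j^2-v^2)\oo_\psi^n\to0$. Thus $v_j^2\to v^2$ in $L^1$, which proves (1).

By (1) and approximation in $W^{4,q}$, it suffices to prove (2) and (3) for $\psi\in\cH$. In this case (3) follows from the convexity and the subslope inequality of Berman--Berndtsson \cite{BB} for $\cM$, and from the convexity of $\cJ_\chi$ due to Chen \cite{Ch2}.

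For (2), let $\gamma_r$ be a smooth path from $a$ to $b$, and let $u(t,r)$ be Chen's smooth $\ee$-geodesic from $\psi$ to $\gamma_r$. Calabi--Chen \cite{CaCh} proved that the $L^2$ norm of the Jacobi field $\partial_ru$ is convex in $t$. This field vanishes at $t=0$, so
$$\|\partial_r\partial_tu(0,r)\|_{2,\psi}\leq\|\partial_r\gamma_r\|_{2,\gamma_r}.$$
We integrate in $r$ and let $\ee\to0$, using that $\ee$-geodesics converge in $C^1$ \cite{Ch1}. Taking the infimum over $\gamma$ gives (2).
\end{proof}

\subsection{Minimizing movements}

We recall the theory of gradient flows in CAT(0) spaces \cite{May,AGS}, as applied to $\cM$ in \cite{St1,BDL}. For $\varphi\in\cE^2$ and $h>0$, the function $\cM+d(\cdot,\varphi)^2/2h$ has a unique minimizer $R_h\varphi$. Let $\cM_h(\varphi)$ be the minimum value. The map $R_h$ is $1$-Lipschitz, and
\begin{equation}\label{strong}
\cM(u)+\frac{d(u,\varphi)^2}{2h}\geq\cM_h(\varphi)+\frac{d(u,R_h\varphi)^2}{2h},\qquad u\in\cE^2.
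\end{equation}
The weak Calabi flow is $\varphi_t=\lim_{k\to\infty}(R_{t/k})^k\varphi_0$. It is a continuous contraction semigroup on $\cE^2$, and for $u\in\cE^2$, $t\geq0$, $h>0$,
\begin{equation}\label{EVI}
d(\varphi_{t+h},u)^2-d(\varphi_t,u)^2\leq2h\big(\cM(u)-\cM(\varphi_{t+h})\big).
\end{equation}
For $t>0$ the energy $\cM(\varphi_t)$ and the slope
$$s(t)=\sup_{u\neq\varphi_t}\frac{(\cM(\varphi_t)-\cM(u))_+}{d(\varphi_t,u)}$$
are finite. The function $s$ is nonincreasing and right continuous, and
\begin{equation}\label{energy}
d(\varphi_t,\varphi_{t'})\leq\int_t^{t'}s,\qquad \cM(\varphi_t)-\cM(\varphi_{t'})=\int_t^{t'}s^2,\qquad 0<t<t'.
\end{equation}
A smooth solution of \eqref{flow} coincides with the weak flow having the same initial value \cite{St2}.

The next lemma compares the time steps $h$ and $h/2$.

\begin{lem}\label{lemmid}
Fix $t>0$, and put $\varphi=\varphi_t$, $s=s(t)$ and $\delta(h)=s(t)^2-s(t+h)^2$. Let $m_h$ be the midpoint of $\varphi$ and $R_h\varphi$. Then
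\begin{gather}
d(\varphi,R_h\varphi)\leq hs,\label{step}\\
\cM(\varphi)-\frac h2s^2\leq\cM_h(\varphi)\leq\cM(\varphi)-\frac h2\big(s^2-\delta(h)\big),\label{moreau}\\
d(m_h,R_{h/2}\varphi)\leq\frac h2\,\delta(h)^{1/2}.\label{mid}
\end{gather}
\end{lem}

\begin{proof}
We have $\cM(u)\geq\cM(\varphi)-s\,d(u,\varphi)$ for all $u$. This gives the first inequality in \eqref{moreau}. Together with \eqref{strong} for $u=\varphi$, it also gives \eqref{step}. By \eqref{energy} and the Cauchy--Schwarz inequality,
$$\cM(\varphi_{t+h})+\frac{d(\varphi_{t+h},\varphi)^2}{2h}\leq\cM(\varphi)-\frac12\int_t^{t+h}s(\tau)^2d\tau\leq\cM(\varphi)-\frac h2s(t+h)^2,$$
which proves the second inequality in \eqref{moreau}. Finally, convexity and \eqref{moreau} give
$$\cM(m_h)+\frac{d(m_h,\varphi)^2}{h}\leq\frac{\cM(\varphi)+\cM_h(\varphi)}2\leq\cM_{h/2}(\varphi)+\frac h4\delta(h).$$
Now \eqref{mid} follows from \eqref{strong} with the step $h/2$.
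\end{proof}

\section{Estimates}

From now on $n=2$, except in Section 5.4. In this section $\psi\in\cW$ is normalized by $\sup_X\psi=0$, and $T=\tr_\oo\oo_\psi$. Note that $\tr_\psi\oo=Te^{-F}$. All constants may depend on $(X,\oo)$. By \cite{Ti} we can fix $\alpha\in(0,1]$ such that
\begin{equation}\label{alpha}
\int_Xe^{-\alpha w}\oo^2\leq C\quad\hbox{for all $\oo$-psh $w$ with $\sup_Xw=0$.}
\end{equation}

The hypotheses below bound $\Delta_\psi F$ in terms of a constant $A$ and a function $g\geq0$. If we approximate $\psi$ in $W^{4,q}$ by smooth potentials, with $q$ large, then $\Delta_\psi F$ converges in $L^q$. So the hypotheses persist with $A+1$ in place of $A$ and a slightly larger $g$. Thus in the proofs we may assume that $\psi$ is smooth, and then that $g$ is smooth and positive.

\subsection{The volume form}

\begin{lem}\label{lemC0}
Let $0<\ee\leq\alpha/4$. Suppose that
$$\Ent(\psi)\leq A,\qquad \Delta_\psi F\geq-g-A(1+\tr_\psi\oo),\qquad \|g\|_{2,\psi}<\ee.$$
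Then $\|\psi\|_{L^\infty}\leq C(A,\ee)$.
\end{lem}

\begin{proof}
Put $f=\sqrt{1+F^2}-\psi$. Jensen's inequality and \eqref{alpha} give $\int_X(-\alpha\psi-F)\oo_\psi^2\leq C$. Hence $b:=\int_Xf\oo_\psi^2\leq C$. By Yau's theorem \cite{Yau} there are $w,w'\in\cH$ with supremum zero such that
$$\oo_w^2=\frac{g^2}{\|g\|_{2,\psi}^2}\,\oo_\psi^2,\qquad \oo_{w'}^2=\frac fb\,\oo_\psi^2.$$
The arithmetic-geometric mean inequality gives
\begin{equation}\label{aux}
\ee\Delta_\psi w\geq g-\tr_\psi\oo,\qquad \Delta_\psi w'\geq2(f/b)^{1/2}-\tr_\psi\oo.
\end{equation}
Let $\la=A+2$ and $H=F+\ee w+\ee w'-\la\psi$. Since $\Delta_\psi\psi=2-\tr_\psi\oo$, we get
$$\Delta_\psi H\geq2\ee(f/b)^{1/2}-A-2\la.$$
At a maximum point of $H$ we therefore have $f\leq C$, and so $H\leq\la f\leq C$. As $\psi\leq0$, it follows that
\begin{equation}\label{Fup}
F\leq C-\ee w-\ee w'.
\end{equation}
By \eqref{alpha}, $e^F$ is bounded in $L^2$. Ko\l odziej's estimate \cite{Ko} now bounds $\psi$.
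\end{proof}

\subsection{The critical estimate}

In the next result it is essential that $\ee_q$ does not depend on $A$.

\begin{prop}\label{crit}
For every $q\geq1$ there is $\ee_q>0$, depending only on $q$ and $(X,\oo)$, with the following property. If
$$\Ent(\psi)\leq A,\qquad |\Delta_\psi F|\leq g+A(1+\tr_\psi\oo),\qquad \|g\|_{2,\psi}<\ee_q,$$
then
$$\|\psi\|_{L^\infty}+\int_X\big(e^{q|F|}+T^q\big)\oo^2\leq C(A,q).$$
\end{prop}

\begin{proof}
Let $\Delta$ be the Laplacian of $\oo$. The Aubin--Yau inequality \cite{Yau} reads
\begin{equation}\label{AY}
\Delta_\psi\log T\geq\frac{\Delta F}{T}-C_2\tr_\psi\oo,
\end{equation}
where $C_2$ depends only on $\oo$. Put
$$m=2q-1,\qquad \kappa=1+\max\{m,C_2\},\qquad \ee=\ee_q=\frac{\alpha}{4m\kappa}.$$
Lemma \ref{lemC0} bounds $\psi$, and we keep the notation $w,w',\la$ of its proof.

Let $\theta=\ee w-\la\psi$ and $G=F-\theta$. By \eqref{aux},
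\begin{equation}\label{DG}
\Delta_\psi G\leq C-\tr_\psi\oo.
\end{equation}
At a minimum point of $G$ we have $2e^{-F/2}\leq\tr_\psi\oo\leq C$. Since $w\leq0$ and $\psi$ is bounded, this bounds $G$ from below. Together with \eqref{Fup} we obtain
\begin{equation}\label{Gbounds}
-C\leq G\leq C-2\ee w-\ee w',\qquad -C+\ee w\leq F\leq C-\ee w-\ee w'.
\end{equation}
Because $m\kappa\geq2q$, the choice of $\ee$ and \eqref{alpha} give
\begin{equation}\label{expint}
\int_X\big(e^{2q|F|}+e^{m\kappa G}\big)\oo^2\leq C.
\end{equation}

Now let $U=Te^{-\kappa G}$ and $B=F-\kappa G=(1-\kappa)F+\kappa\theta$. By \eqref{AY} and \eqref{DG},
\begin{equation}\label{DU}
\Delta_\psi\log U\geq\frac{\Delta F}{T}+\tr_\psi\oo-C.
\end{equation}
We have $\Delta w\geq-2$ and $\Delta\psi=T-2$, so $\Delta\theta\geq-\la T$. Since $\kappa\geq2$,
$$\Delta F=\frac{\kappa\Delta\theta-\Delta B}{\kappa-1}\geq-2\la T-\frac{\Delta B}{\kappa-1}.$$
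Observe that $T^{-1}U^m\oo_\psi^2=U^{m-1}e^B\oo^2$ and $|\Na\cdot|_\oo^2\leq T|\Na\cdot|_\psi^2$. Integrating by parts,
\begin{align*}
-\int_XU^{m-1}e^B\Delta B\,\oo^2&=\int_XU^{m-1}e^B\Big(|\Na B|_\oo^2+(m-1)\langle\Na\log U,\Na B\rangle_\oo\Big)\oo^2\\
&\geq-\frac{(m-1)^2}{4}\int_XU^m|\Na\log U|_\psi^2\,\oo_\psi^2.
\end{align*}
We multiply \eqref{DU} by $U^m$ and integrate against $\oo_\psi^2$. The result is
$$\Big(m-\frac{(m-1)^2}{4(\kappa-1)}\Big)\int_XU^m|\Na\log U|_\psi^2\,\oo_\psi^2+\int_XU^m\tr_\psi\oo\;\oo_\psi^2\leq C_3\int_XU^m\oo_\psi^2.$$
The first term is nonnegative, and $\tr_\psi\oo\;\oo_\psi^2=T\oo^2$. Hence
$$\int_XU^mT\,\oo^2\leq C_3\int_XU^me^F\oo^2.$$
The part of the right side where $T\geq2C_3e^F$ is absorbed by the left side. On the remaining part $U^me^F\leq Ce^{2qF}$, because $G\geq-C$. By \eqref{expint} we conclude that
$$\int_XT^{2q}e^{-m\kappa G}\oo^2=\int_XU^mT\,\oo^2\leq C.$$
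The Cauchy--Schwarz inequality and \eqref{expint} now bound $\int_XT^q\oo^2$.
\end{proof}

\subsection{The subcritical estimate}

We need the following known result on the Monge--Amp\`ere equation. If $\oo_\psi^2=e^F\oo^2$ and $F$ is bounded in $W^{1,r}$ for some $r>4$, then $T$ is bounded, by Chen--He \cite{CH3}. Since $F$ is then H\"older continuous, $\psi$ is bounded in $C^{2,\gamma}$ for some $\gamma=\gamma(r)>0$, by \cite{Wa}.

\begin{prop}\label{sub}
Let $p>2$. Suppose that
$$\Ent(\psi)\leq A,\qquad |\Delta_\psi F|\leq g+A\tr_\psi\oo,\qquad \|g\|_{p,\psi}\leq A.$$
Then $\oo_\psi\geq C^{-1}\oo$ and $\|\psi\|_{C^{2,\gamma}}\leq C$, where $C=C(A,p)$ and $\gamma=\gamma(p)>0$.
\end{prop}

\begin{proof}
We have $\|(g-K)_+\|_{2,\psi}^2\leq A^pK^{2-p}$, which is small for large $K$. So Proposition \ref{crit} applies for every $q$, and $e^{|F|}$, $T$ and $\tr_\psi\oo$ are bounded in every $L^q$. Put $f=\Delta_\psi F$ and $b=|f|+\tr_\psi\oo$, and fix $p_1\in(2,p)$. By H\"older's inequality, $be^{aF}$ is bounded in $L^{p_1}$ for each fixed $a$.

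Let $Y=1+e^{F/2}|\Na F|_\psi^2$. We compute in a unitary frame for $\oo_\psi$, with its covariant derivatives. The Bochner formula and $\Ric(\oo_\psi)=\rho-\pbp F$ give, as in \cite{CC1},
$$e^{-F/2}\Delta_\psi Y=\big|F_{ij}+\tfrac12F_iF_j\big|^2+|F_{i\bar j}|^2+2\langle\Na f,\Na F\rangle_\psi+\rho_{i\bar j}F_{\bar i}F_j+\tfrac12f|\Na F|_\psi^2.$$
Therefore
$$\Delta_\psi Y\geq2e^{F/2}\langle\Na f,\Na F\rangle_\psi-CbY.$$
We multiply by $Y^k$, where $k=1-2/p_1\in(0,1)$, and integrate by parts so that no derivative falls on $f$:
\begin{align*}
k\int_XY^{k-1}|\Na Y|_\psi^2\,\oo_\psi^2\leq{}&2\int_Xfe^{F/2}\Big(Y^kf+\tfrac12Y^k|\Na F|_\psi^2+kY^{k-1}\langle\Na Y,\Na F\rangle_\psi\Big)\oo_\psi^2\\
&+C\int_XbY^{k+1}\oo_\psi^2.
\end{align*}
Set $Q=Y^{(k+1)/2}$. Using the Cauchy--Schwarz inequality, $e^{F/2}|\Na F|_\psi^2\leq Y$, and then H\"older's inequality, we get
\begin{equation}\label{DQ}
\int_X|\Na Q|_\psi^2\,\oo_\psi^2\leq C\int_X\big(b^2e^{3F/2}Y^k+be^FQ^2\big)\oo^2\leq C\|Y\|_{L^1}^k+C\|Q\|_{L^{\nu_0}}^2,
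\end{equation}
where $\nu_0=2p_1/(p_1-1)<4$. Moreover,
$$\|Q\|_{L^1}\leq\|Y\|_{L^1}=1+\int_Xe^{-F/2}|\Na F|_\psi^2\,\oo_\psi^2=1+2\int_Xfe^{F/2}\oo^2\leq C.$$

Since $|\Na Q|_\oo^2\leq(Te^{-F})\,e^F|\Na Q|_\psi^2$, the left side of \eqref{DQ} controls $\|\Na Q\|_{L^\sigma}^2$ for every $\sigma<2$. Choose $\nu\in(\nu_0,4)$ with $\nu(k+1)>4$. The Sobolev inequality of $\oo$ gives
$$\|Q\|_{L^\nu}^2\leq C+C\|Q\|_{L^{\nu_0}}^2.$$
Interpolating $L^{\nu_0}$ between $L^1$ and $L^\nu$, we find $\|Q\|_{L^\nu}\leq C$. So $Y$ is bounded in $L^{\nu(k+1)/2}$, and this exponent exceeds $2$. As $|\Na F|_\oo^2\leq Te^{-F/2}Y$, the function $F$ is bounded in $W^{1,r}$ for some $r>4$. The result quoted above bounds $T$ and $\|\psi\|_{C^{2,\gamma}}$. Since $F$ is bounded, $\oo_\psi\geq C^{-1}\oo$.
\end{proof}

\section{Regularity of the minimizing movements}

In this section we show that one implicit time step turns a bounded potential into a K\"ahler metric with controlled scalar curvature.

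\begin{theo}\label{res}
Let $\varphi$ be a bounded $\oo$-psh function, let $h>0$, and put $\psi=R_h\varphi$. Then $\psi\in\cW$, and
\begin{equation}\label{Sdp}
\|\tS_\psi\|_{p,\psi}\leq\frac{d_p(\varphi,\psi)}{h},\qquad 2\leq p<\infty.
\end{equation}
\end{theo}

We will solve the Euler--Lagrange equation $\tS_\psi=-v(\psi,\varphi)/h$ by deforming it to a twisted constant scalar curvature equation. The following lemma gives the a priori bound.

\begin{lem}\label{lemap}
Let $\varphi\in\cH$, $\sigma\in[0,1]$ and $\tau\geq0$, and let $\chi$ be a K\"ahler form. Suppose that $\psi\in\cW$ satisfies
$$\tS_\psi=\tau(\tr_\psi\chi-2)-\frac\sigma h\,v(\psi,\varphi),$$
and that $\|\varphi\|_{L^\infty}$, $\Ent(\psi)$, $d_1(0,\psi)$, $\tau$, $\|\chi\|_{C^0}$ and $1/h$ are at most $A$. Then $\oo_\psi\geq C^{-1}\oo$ and $\|\psi\|_{W^{4,q}}\leq C$, where $C=C(A,q)$.
\end{lem}

\begin{proof}
By \eqref{basic}, $|\sup_X\psi|\leq C$. So $v(\psi,\varphi)\geq-C$ by \eqref{vbound}, and \eqref{DF} gives
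$$\Delta_\psi F\geq-C(1+\tr_\psi\oo).$$
Lemma \ref{lemC0} bounds $\psi$. Then \eqref{vbound} gives $|v(\psi,\varphi)|\leq C$, so Proposition \ref{sub} applies. Now $\Delta_\psi$ is uniformly elliptic with H\"older coefficients, and $\Delta_\psi F$ is bounded. Thus $F$ is bounded in every $W^{2,q}$. Differentiating $\oo_\psi^2=e^F\oo^2$, we bound $\psi$ first in $C^{3,\gamma}$ and then in $W^{4,q}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{res}]
We first assume that $\varphi\in\cH$. Let $\zeta$ solve $\Delta_\varphi\zeta=\tS_\varphi$. For a large constant $\la$, put
$$\eta=\varphi+\zeta/\la,\qquad \chi=\oo+\pbp\eta>0.$$
For $\sigma\in[0,1]$ we consider the equation
\begin{equation}\label{path}
\tS_\psi=(1-\sigma)\la(\tr_\psi\chi-2)-\frac\sigma h\,v(\psi,\varphi),\qquad E(\psi)=E(\varphi).
\end{equation}
By the choice of $\chi$, $\psi=\varphi$ is a solution at $\sigma=0$.

\begin{claim}\label{claim1}
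For a suitable $\la$, the solutions $\psi\in\cW$ of \eqref{path} are bounded in every $W^{4,q}$ and satisfy $\oo_\psi\geq C^{-1}\oo$, uniformly in $\sigma$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim1}]
Comparing first variations, we have $\cJ_\chi(\psi)=\cJ_\oo(\psi)+\int_X\eta(\oo_\psi^2-\oo^2)$. The functional $\cJ_\oo$ is Aubin's $I-J$, and on a level set of $E$ it is bounded below by $c\,d_1(0,\cdot)-C$ for some $c>0$ \cite{DR}. Hence
$$\cJ_\chi(\psi)\geq c\,d_1(0,\psi)-C,$$
with $c$ independent of $\la$. We fix $\la$ such that $c\la\geq2C_1+2$.

Let $K_\sigma=\cM+(1-\sigma)\la\cJ_\chi$. For a solution $\psi$, Lemma \ref{lemv}(3) and \eqref{dp} give
$$K_\sigma(\psi)+\frac\sigma h\,d(\psi,\varphi)^2\leq K_\sigma(\varphi)\leq C.$$
We combine this with \eqref{CT}. If $\sigma\leq1/2$, the left side is at least $\Ent(\psi)+d_1(0,\psi)-C$. If $\sigma\geq1/2$, it is at least $\Ent(\psi)-C_1d_1(0,\psi)+d(\psi,\varphi)^2/2h-C$. In both cases $\Ent(\psi)$ and $d_1(0,\psi)$ are bounded, and Lemma \ref{lemap} applies.
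\end{proof}

\begin{claim}\label{claim2}
Equation \eqref{path} has a solution in $\cW$ at $\sigma=1$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim2}]
Let $\mathcal X$ be the Banach space of $f\in C^{1,1/2}(X)$ with $\int_Xf\oo^2=0$. For $f\in\mathcal X$, let $\psi(f)$ be the potential such that $\oo_{\psi(f)}^2$ is a constant multiple of $e^f\oo^2$ and $E(\psi(f))=E(\varphi)$. It exists and is unique by \cite{Yau}, the result quoted in Section 3.3, and Schauder theory. The same estimates show that $f\mapsto\psi(f)$ takes bounded sets to bounded sets of $C^{3,1/2}$ with uniformly positive metrics. This map is smooth by the implicit function theorem.

With $\psi=\psi(f)$, define $\Theta_\sigma(f)\in\mathcal X$ by
$$\Delta_\psi\Theta_\sigma(f)=\tr_\psi\rho-\bar S-(1-\sigma)\la(\tr_\psi\chi-2)+\frac\sigma h\,v(\psi,\varphi).$$
By \eqref{dp}, the right side has integral zero against $\oo_\psi^2$. It is bounded in $L^\infty$ on bounded sets, and by Lemma \ref{lemv}(1) it depends continuously on $(\sigma,f)$ in $L^q$. For $q>8$ the embedding $W^{2,q}\subset C^{1,1/2}$ is compact. So $\Theta:[0,1]\times\mathcal X\to\mathcal X$ is continuous and compact. By \eqref{DF} and elliptic regularity, its fixed points correspond to the solutions of \eqref{path} in $\cW$. They form a bounded set by Claim \ref{claim1}. Hence the Leray--Schauder degree of $\mathrm{id}-\Theta_\sigma$ on a large ball is independent of $\sigma$.

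At $\sigma=0$ every solution is smooth and has constant $\chi$-twisted scalar curvature. Since $\chi>0$, such a metric is unique in its class \cite{BB,BDL}. So $\varphi$ is the only solution. The map $\Theta_0$ is smooth. An element of the kernel of the derivative of $\mathrm{id}-\Theta_0$ at this fixed point gives a smooth function $u$ in the kernel of the Hessian of $K_0$ at $\varphi$. This Hessian is
$$\int_X\Big(|\bar\partial\Na^{1,0}u|_\varphi^2+\la\,|\Na^{1,0}u|_\chi^2\Big)\oo_\varphi^2,$$
where the gradient is taken with respect to $\oo_\varphi$. So $u$ is constant and the kernel is trivial. Thus the degree is $\pm1$, and the claim follows.
\end{proof}

Let $\psi$ be given by Claim \ref{claim2}, and put $v=v(\psi,\varphi)$, so that $\tS_\psi=-v/h$. For $a\in\cH$ and $v_a=v(\psi,a)$, parts (2) and (3) of Lemma \ref{lemv} give
\begin{align*}
\cM(a)+\frac{d(a,\varphi)^2}{2h}&\geq\cM(\psi)+\frac{(v,v_a)_\psi}{h}+\frac{\|v-v_a\|_{2,\psi}^2}{2h}\\
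&\geq\cM(\psi)+\frac{\|v\|_{2,\psi}^2}{2h}=\cM(\psi)+\frac{d(\psi,\varphi)^2}{2h}.
\end{align*}
Since $\cH$ is dense in energy, $\psi=R_h\varphi$. By \eqref{dp}, equality holds in \eqref{Sdp}.

Now let $\varphi$ be only bounded. Choose a sequence $\varphi_j\in\cH$ decreasing to $\varphi$, and put $\psi_j=R_h\varphi_j$. Then $\psi_j\to\psi$ in $\cE^2$. We have
$$\cM(\psi_j)+\frac{d(\psi_j,\varphi_j)^2}{2h}\leq\frac{d(0,\varphi_j)^2}{2h}\leq C,$$
so $\Ent(\psi_j)$ is bounded by \eqref{CT}. By Lemma \ref{lemap} with $\tau=0$, the $\psi_j$ are bounded in every $W^{4,q}$ and their metrics are uniformly positive. Hence $\psi\in\cW$, $\psi_j\to\psi$ in $C^3$, and $\tS_{\psi_j}\to\tS_\psi$ weakly in $L^p$. By \eqref{interp}, $d_p(\varphi_j,\psi_j)\to d_p(\varphi,\psi)$. So \eqref{Sdp} passes to the limit.
\end{proof}

\section{Proof of main results}

\subsection{Proof of Theorem \ref{theo2}}

Fix $t>0$, and let $\varphi=\varphi_t$, $s$ and $\delta(h)$ be as in Lemma \ref{lemmid}. We call a sequence $\psi_j\in\cW$ {\it adapted} if
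$$d(\psi_j,\varphi)\to0,\qquad \limsup_{j\to\infty}\|\tS_{\psi_j}\|_{2,\psi_j}\leq s.$$
We write $\tS_j,F_j,T_j$ for the quantities attached to $\psi_j$.

\begin{lem}\label{lemad}
Along an adapted sequence, $\Ent(\psi_j)$ and $\|\psi_j\|_{L^\infty}$ are bounded, and so is $\int_X(e^{q|F_j|}+T_j^q)\oo^2$ for every $q$.
\end{lem}

\begin{proof}
Lemma \ref{lemv}(3) with $a=0$ bounds $\cM(\psi_j)$ from above. So $\Ent(\psi_j)$ is bounded by \eqref{CT}. Also $|\sup_X\psi_j|\leq C$ by \eqref{basic}.

Fix $q$ and put $\ee=\ee_q/3$. Since $s(\cdot)$ is right continuous, there is $h>0$ with $\delta(h)<\ee^2$. By \eqref{moreau} and density in energy, there is $a\in\cH$ such that
$$\cM(a)+\frac{d(a,\varphi)^2}{2h}\leq\cM(\varphi)-\frac h2(s^2-\ee^2).$$
Let $v_j=v(\psi_j,a)$. By Lemma \ref{lemv}(3) and \eqref{dp},
$$\Big\|\tS_j-\frac{v_j}h\Big\|_{2,\psi_j}^2\leq\|\tS_j\|_{2,\psi_j}^2+\frac2h\Big(\cM(a)-\cM(\psi_j)+\frac{d(a,\psi_j)^2}{2h}\Big).$$
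As $\cM$ is lower semicontinuous, the upper limit of the right side is at most $\ee^2$.

Next choose $a'\in\cH$ with $C_0\,d(a',\varphi)<\ee h$. By \eqref{vbound} and the bound on $\sup_X\psi_j$,
$$|v_j|\leq C+|a'-\psi_j|.$$
By \eqref{basic}, $\|a'-\psi_j\|_{2,\psi_j}<\ee h$ for large $j$. Therefore
$$|\tS_j|\leq K+g_j,\qquad \|g_j\|_{2,\psi_j}<3\ee=\ee_q$$
for all large $j$, with $K$ independent of $j$. In view of \eqref{DF}, Proposition \ref{crit} applies to $\psi_j-\sup_X\psi_j$.
\end{proof}

Adapted sequences exist. Indeed, let $h_j=2^{-j}$, choose $u_j\in\cH$ with $d(u_j,\varphi)\leq h_j^2$, and put $\psi_j=R_{h_j}u_j$. Since $R_{h_j}$ is $1$-Lipschitz, \eqref{step} gives
$$d(u_j,\psi_j)\leq h_js+2h_j^2.$$
So $\psi_j$ is adapted, by Theorem \ref{res}.

By Lemma \ref{lemad}, $\psi_j$ is bounded and $\Delta\psi_j=T_j-2$ is bounded in $L^q$. Thus $\psi_j$ is bounded in $W^{2,q}$ for every $q$. It follows that $\varphi\in W^{2,q}$ and that $\psi_j\to\varphi$ uniformly. The measures $e^{F_j}\oo^2$ then converge weakly to $\oo_\varphi^2$. So $\oo_\varphi^2=e^{F_t}\oo^2$, where $e^{F_t}$ is the weak $L^q$ limit of $e^{F_j}$. Since $x\mapsto x^{-q}$ is convex on $(0,\infty)$, we also have
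$$\int_Xe^{-qF_t}\oo^2\leq\liminf_{j\to\infty}\int_Xe^{-qF_j}\oo^2<\infty.$$
This completes the proof of Theorem \ref{theo2}.

\subsection{Proof of Theorem \ref{theo1}}

The main step is the following regularity criterion.

\begin{theo}\label{criterion}
Let $t>0$, and suppose that $s(t)^2-s(t+h)^2=O(h^\beta)$ as $h\downarrow0$ for some $\beta>0$. Then $\varphi_t\in C^{2,\gamma}$ for some $\gamma>0$, and $\oo_{\varphi_t}>0$. Moreover, the weak flow is a smooth solution of \eqref{flow} on $(t,t+t_0)$ for some $t_0>0$.
\end{theo}

\begin{proof}
Put $\varphi=\varphi_t$, $h_j=2^{-j}$ and $\psi_j=R_{h_j}\varphi$. By Theorem \ref{theo2}, $\varphi$ is bounded. So Theorem \ref{res} and \eqref{step} show that $\psi_j\in\cW$ is an adapted sequence. By Lemma \ref{lemad}, the entropies of the $\psi_j$ are bounded, and there is $B$ with $|\varphi|,|\psi_j|\leq B$ for all $j$. The midpoint $m_j$ of $\varphi$ and $\psi_j$ then also satisfies $|m_j|\leq B$.

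Fix $p\in(2,2+\beta)$, and let $a_j=d_p(\varphi,\psi_j)/h_j$. The weak geodesic has constant speed for $d_p$, so $d_p(\varphi,m_j)=h_{j+1}a_j$. By \eqref{interp} and \eqref{mid},
$$d_p(m_j,\psi_{j+1})^p\leq C\,d(m_j,\psi_{j+1})^2\leq Ch_j^2\,\delta(h_j)\leq Ch_j^{2+\beta}.$$
The triangle inequality gives
$$a_{j+1}\leq a_j+Ch_j^{\frac{2+\beta}{p}-1}.$$
The exponent is positive, so the sequence $a_j$ is bounded. By \eqref{Sdp}, $\|\tS_{\psi_j}\|_{p,\psi_j}$ is bounded. Proposition \ref{sub} now shows that the $\psi_j$ are bounded in $C^{2,\gamma}$ and that $\oo_{\psi_j}\geq C^{-1}\oo$. Their limit $\varphi$ has the same properties.

He--Zeng \cite{HZ} proved that \eqref{flow} has a short time solution from any potential whose K\"ahler form is continuous and positive. This solution $\tilde\varphi_\tau$, $0<\tau<t_0$, is smooth, and it converges uniformly to $\varphi$ as $\tau\to0$. After any positive time it is a weak Calabi flow, so the contraction property gives
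$$d(\tilde\varphi_\tau,\varphi_{t+\tau})\leq d(\tilde\varphi_{\tau'},\varphi_{t+\tau'}),\qquad 0<\tau'<\tau.$$
The right side tends to zero as $\tau'\to0$. Hence $\tilde\varphi_\tau=\varphi_{t+\tau}$.
\end{proof}

Let $\Omega\subset(0,\infty)$ be the open set of times near which the weak flow is a smooth solution of \eqref{flow}, and let $\Sigma$ be its complement. Let $\cB$ be the set of $t>0$ at which the hypothesis of Theorem \ref{criterion} fails for every $\beta>0$. By that theorem, each point of $\Sigma\setminus\cB$ is the left endpoint of a component of $\Omega$. So $\Sigma\setminus\cB$ is countable.

It remains to estimate $\cB$. As $s^2$ is nonincreasing and right continuous, there is a Radon measure $\mu$ on $(0,\infty)$ with
$$\mu((t,t+h])=s(t)^2-s(t+h)^2.$$
Fix $\beta>0$. At every $t\in\cB$ we have
$$\limsup_{h\downarrow0}\,h^{-\beta}\mu([t-h,t+h])=\infty.$$
The set of points where a Radon measure has infinite upper $\beta$-density has $\beta$-dimensional Hausdorff measure zero \cite[Theorem 6.9]{Mat}. Since $\beta>0$ is arbitrary, $\cB$ has Hausdorff dimension zero, and so does $\Sigma$. This proves Theorem \ref{theo1}.

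\subsection{Proof of Corollary \ref{cor}}

Let $a\in\cH$. By \eqref{EVI}, $\cM(\varphi_t)\leq\cM(a)+d(\varphi_0,a)^2/2t$. So the upper limit of $\cM(\varphi_t)$ is at most $\inf_\cH\cM$. For $t\notin\Sigma$ we have $\varphi_t\in\cH$, and the statement on the $K$-energy follows.

On $\Omega$ we have $\frac d{dt}\cM(\varphi_t)=-\Ca(\varphi_t)$. Comparing with \eqref{energy}, we get $\Ca(\varphi_t)=s(t)^2$ for $t\in\Omega$. Let $s_\infty=\lim_{t\to\infty}s(t)$. Lemma \ref{lemv}(3) and density in energy give
$$\cM(\varphi_t)\geq\cM(a)-\Ca(a)^{1/2}d(a,\varphi_t).$$
We divide by $t$, let $t\to\infty$ and use \eqref{energy}. This gives $s_\infty^2\leq\Ca(a)^{1/2}s_\infty$, that is, $s_\infty^2\leq\Ca(a)$. Hence $s_\infty^2=\inf_\cH\Ca$, and the corollary is proved.

\subsection{Proof of Theorem \ref{theo3}}

Let $X=\mathbb{CP}^n$ with $n\geq3$. Its moment polytope is, up to scale,
$$P=\{x\in\mathbb R^n\;|\;x_i\geq0,\ |x|:=x_1+\cdots+x_n\leq1\}.$$
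The Legendre transform identifies the torus invariant elements of $\cE^2$ with the convex functions $u\in L^2(P)$. It turns $d$ into a constant multiple of the $L^2(P)$ distance, and bounded potentials into bounded functions \cite{DG}. By uniqueness, the weak flow preserves torus invariance.

For smooth invariant metrics, Donaldson's formula \cite{Do} says that, up to a positive factor and an additive constant,
$$\cM(u)=-\int_P\log\det D^2u\,dx+\int_{\partial P}u\,d\sigma-A_P\int_Pu\,dx,$$
where $A_P>0$ is a constant. So if $w\geq0$ is smooth and convex on $P$, then
\begin{equation}\label{toric}
\cM(u+w)\leq\cM(u)+C\int_{\partial P}w\,d\sigma.
\end{equation}
The approximations in energy of \cite{BDL} can be chosen torus invariant. Hence, by lower semicontinuity, \eqref{toric} holds for all convex $u\in L^2(P)$.

Take $u_0=|x|^{-5/4}$. It is convex, and it lies in $L^2(P)$ because $n\geq3$. Let $u_t$ be its weak flow. By \eqref{energy}, $t\mapsto u_t$ is locally Lipschitz from $(0,\infty)$ to $L^2(P)$. At a time of differentiability, we apply \eqref{EVI} with the competitor $u_t+w$ and let $h\to0$. Together with \eqref{toric}, this gives
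$$\frac d{dt}\int_Pu_tw\,dx\geq-C\int_{\partial P}w\,d\sigma.$$
Let $f\geq0$ be a smooth convex function with $f(0)>0$ and $f=0$ on $[1,\infty)$. We take $w=f(|x|/\ell)$ with $0<\ell<1$ and integrate in time:
$$\int_Pu_tw\,dx\geq c\,\ell^{n-5/4}-Ct\,\ell^{n-1},\qquad \int_Pw\,dx=c'\ell^n,$$
where $c,c'>0$ do not depend on $\ell$. Letting $\ell\to0$, we see that $\sup_Pu_t=\infty$ for every $t\geq0$. The theorem is proved.

\end{document}
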